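\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{hyp}{Hypothesis}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{defi}[lemma]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\TT}{\mathcal T}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathcal D}
\newcommand{\AAA}{\mathcal A}
\newcommand{\BB}{\mathcal B}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\del}{\partial}
\newcommand{\yy}{\mathbf y}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hess}{\operatorname{Hess}}

\begin{document}

\title{\bf Robust quasicrystalline ground states\\ for isotropic free energies}
\author{Claude}
\date{Autonomous unpublished manuscript}
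\maketitle

\begin{abstract}
We study a real scalar field in the plane or in space, with a local free energy invariant under all Euclidean motions. We exhibit open sets of such free energies for which every ground state is a smooth quasi-periodic pattern. Its symmetry can be icosahedral, or planar of any non-crystallographic order. We also obtain quasipatterns which bifurcate from the uniform state for all small values of the bifurcation parameter and are global minimisers. No non-degeneracy condition is imposed on the terms which select the resonant phase of the pattern. The proof carries over the phase locking argument of Corsi and Gentile, and turns their auxiliary function into a calibration.
\end{abstract}

\section{Introduction}

This paper is concerned with the persistence of quasicrystalline ground states under small perturbations which respect the symmetries of space and are otherwise arbitrary. Take a real field $u$ on $\R^d$, $d=2,3$, with free energy
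\begin{equation}\label{eq:energy}
\int L(ju(x))\,{\rm d}x ,
\end{equation}
where $ju(x)$ collects the derivatives of $u$ at $x$ of order at most $s$, and $L$ is bounded below and invariant under $O(d)$. A \emph{ground state} is a random field $u\in H^s_{\rm loc}(\R^d)$, with translation invariant law, which minimises the energy density $\mathbb E\int_{[0,1]^d}L(ju)\,{\rm d}x$ among all such fields. Periodic and quasi-periodic fields are included by choosing their phase at random.

Since the discovery of quasicrystals, their stability has been explained by functionals of this kind \cite{Bak,MT,Lev,LP}. One superposes a few plane waves, compares the energy with that of other trial patterns, and finds regions of parameters where a quasi-periodic pattern wins. This leaves a basic problem open: \emph{is there a non-empty open set of free energies \eqref{eq:energy} whose ground states are all quasicrystals?} There are two difficulties. The nonlinearity generates a dense set of wave vectors, so that the very existence of the pattern is a small divisor problem \cite{RR}. Moreover, the pattern has to beat all competitors, including its periodic approximants and fields with defects.

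The rigorous results concern the first difficulty. For the planar Swift--Hohenberg equation, Iooss and Rucklidge \cite{IR1} constructed quasipatterns up to an exponentially small error. Exact solutions were obtained by Braaksma, Iooss and Stolovitch \cite{BIS}; see \cite{BI,IR2} for convection and for superposed hexagons. These theorems require the exclusion of parameter values and do not give minimality. In \cite{MRRZ} the small divisors are avoided by letting the pattern depend on time.

The second difficulty belongs to the crystal problem \cite{BL}. In one dimension, ground states of Lipschitz potentials on the full shift are generically periodic \cite{Con}. In higher dimension, aperiodic tilings provide particular interactions with no periodic ground state \cite{Rad}. Mi\c{e}kisz \cite{Mi} studied their stability, and found lattice gases whose non-periodic ground state survives a class of small two-body perturbations.

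Here we answer the question above in the affirmative. To our knowledge, these are the first quasipatterns of an isotropic scalar equation proved to exist and to be global minimisers for an open set of free energies. Our unperturbed free energies are built for the purpose and involve derivatives of high order. We make no claim about the specific models of \cite{LP,BIS}, or about lattice gases and particle systems.

The main idea comes from Corsi and Gentile \cite{CG}; see also \cite{CG1}. They deal with forced rotators, where the small divisors depend on a resonant phase in a way which cannot be controlled without a non-degeneracy assumption. They use cut-offs to define an auxiliary solution for every phase, and then take an extremum of its averaged Lagrangian. There the Hessian has the favourable sign, and the cut-offs turn out to be inactive. A pentagonal pattern has the same feature: its five wave vectors add up to zero, so that the sum of the five phases is resonant. We use their argument to select this phase. We then show that the auxiliary function is useful also at the phases where it solves nothing, since it yields a sharp lower bound for the energy of an arbitrary field.

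\subsection{Statement of the results}

Let $J$ be the Euclidean space of jets $y=(y_I)_{|I|\le s}$. Here $I$ runs over the words in the letters $1,\dots,d$, $y_I$ is symmetric in the letters, and $ju=(\del_Iu)$. A function on $J$ is called \emph{isotropic} if it is invariant under the natural action of $O(d)$. Let $P$ be the linear map on $J$ such that $P\,ju=(\del_I(1+\Delta)u)_{|I|\le s-2}$.

Given unit vectors $k_1,\dots,k_N\in\R^d$, set $Kx=(k_j\cdot x)_{j=1}^N$, and let $H$ be the closure of $K\R^d$ in $\T^N$, with $\T=\R/2\pi\Z$. We consider three cases, each with a torus of phases $\TT$:
\begin{itemize}
\item[(a)] $d=2$, $N\ge5$ is prime, $k_j={\rm e}^{2\pi{\rm i}j/N}$ and $\TT=\T^N$;
\item[(b)] $d=2$, $N\ge4$, $k_j={\rm e}^{\pi{\rm i}j/N}$ and $\TT=H$;
\item[(c)] $d=3$, $N=6$, the $\pm k_j$ are the vertices of an icosahedron and $\TT=H=\T^6$.
\end{itemize}
We call \emph{leaves} the cosets of $H$ in $\TT$. In case (a) they are the level sets of the \emph{resonant phase} $\beta=\theta_1+\dots+\theta_N\in\T$. In the other cases there is a single leaf, and functions of $\beta$ are understood to be constants.

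The symmetry group $G\subset O(d)$ of $\{\pm k_j\}$ acts on $\R^N$ and on $\TT$ by signed permutations, in such a way that $K$ is equivariant. In case (a) let $G_0$ be the dihedral subgroup which permutes the $k_j$; otherwise let $G_0=G$. Then $G_0$ preserves each leaf.

A \emph{family} is a pair of smooth $G$-invariant functions $U(\theta)$ and $\ka(\beta)$. It defines the patterns
\begin{equation}\label{eq:pattern}
u_{R,\theta}(x)=U\big(\theta+\ka(\beta)KR^{-1}x\big),\qquad R\in O(d),\quad\theta\in\TT .
\end{equation}
The unperturbed family is $U^0=\sum_j\cos\theta_j$, $\ka=1$. Let $\MM\subset J$ be the set of jets of its patterns, and let $\mathcal U$ be a ball centred at $0$ which contains the $2$-neighbourhood of $\MM$. We take
\begin{equation}\label{eq:L}
L(y)=\frac1{2\la}|Py|^2+L_0(y)+f(y),\qquad\la>0 .
\end{equation}

\begin{hyp}\label{hyp:1}
One has $s\ge4N$. The function $L_0\in C^\infty(J)$ is isotropic, vanishes on $\MM$, and satisfies $L_0\ge c\dist(\cdot,\MM)^2$ for some $c>0$.
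\end{hyp}

\begin{hyp}\label{hyp:2}
The function $f\in C^\infty(J)$ is isotropic, $\|f\|_{C^\ell(\mathcal U)}\le\e$, and $f\ge-\e(1+L_0)$ on $J$.
\end{hyp}

Functions $L_0$ as in Hypothesis \ref{hyp:1} exist, because $\MM$ is a compact invariant submanifold (Lemma \ref{lem:jets}).

\begin{theo}\label{thm:1}
Assume Hypothesis \ref{hyp:1}. There are $\ell\in\mathbb N$ and $\e_0,\la_0,C>0$ such that, for all $0<\la\le\la_0$ and all $f$ satisfying Hypothesis \ref{hyp:2} with $\e\le\e_0$, there exist a family with $\|U-U^0\|_{C^1}+\|\ka-1\|_{C^1}\le C(\e+\la)$ and a non-empty compact set $\Omega_*$ of leaves with the following properties.
\begin{enumerate}
\item For $\beta\in\Omega_*$ the pattern \eqref{eq:pattern} solves the Euler--Lagrange equation of \eqref{eq:L}, and no compactly supported variation, of any size, lowers its energy.
\item A translation invariant random field is a ground state if and only if it is almost surely of the form \eqref{eq:pattern} with $\beta\in\Omega_*$.
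\end{enumerate}
\end{theo}

Ground states exist: take $\theta$ uniformly distributed on a leaf in $\Omega_*$. The resulting law is invariant under $RG_0R^{-1}$. The patterns have no non-zero period, since their Fourier coefficients at $\pm\ka Rk_j$ are close to $1/2$ and these vectors generate a dense subgroup of $\R^d$. For fixed $\la$, the functions \eqref{eq:L} fill a neighbourhood in the space of isotropic Lagrangians of order $s$, with the Whitney $C^\ell$ topology. This is the required open set.

The uniformity in $\la$ gives a result at the onset of instability.

\begin{theo}\label{thm:2}
Consider case (a), with $s=4N$. There are isotropic homogeneous polynomials $Q_2,Q_4$ on $J$, of degrees $2$ and $4$, and $\e_1>0$ with the following property. Let $\Psi\in C^\infty(J)$ be isotropic, with $\Psi\ge-\e_1|y|^4$ on $J$ and $\Psi\le\e_1|y|^4$ near $0$. Then, for every sufficiently small $\la>0$, the conclusions of Theorem \ref{thm:1} hold for
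\[
L=\tfrac12|Py|^2+\la Q_2(y)+Q_4(y)+\Psi(y),
\]
with $u_{R,\theta}$ replaced by $\sqrt\la\,u_{R,\theta}$.
\end{theo}

The average of a polynomial of degree at most four on the unperturbed patterns does not depend on $\beta$. So in Theorem \ref{thm:2} the resonant phase is selected by effects of higher order, which may be arbitrarily degenerate.

\subsection{Informal presentation of the proof}

Fix a leaf $\beta$ and look for a critical point $(U,\ka)$ of the averaged energy. The symmetry $G_0$ forces the mean stress to be a scalar, as is known from the elasticity theory of quasicrystals \cite{Lev}. Hence the stress can be cancelled by the dilation $\ka$ alone, which does not spoil the arithmetic properties of the wave vectors.

The remaining equations split into a range equation and a bifurcation equation $e'(\beta)=0$, where $e(\beta)$ is the averaged energy. Roughly, a slow modulation of $\beta$ with wave vector $k$ meets the divisor $c|k|^2+e''(\beta)$. If $e''(\beta)<0$, this can be arbitrarily small, and we have no parameter to exclude.

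Following \cite{CG}, we define an auxiliary family for all $\beta$. At each step of a Newton scheme we correct it only near the points where the current $e$ is almost minimal. At such points $e''$ is almost non-negative, so that the step can be performed. In the limit, the error in the Euler--Lagrange equation on each leaf is much smaller than $(e(\beta)-\min e)^{1/2}$.

To compare with other fields, we subtract from $L$ a divergence built from the auxiliary family. What remains is $e(\beta)$, plus a positive quadratic form in the deviation $z$ of the jet from the family, plus the above error times $z$. The last term is dominated by the other two, and minimality follows from a pointwise inequality.

The subtraction of a divergence is in the tradition of the field theories of Weyl and Lepage \cite{GH}. The moving frame and the regularisation used in the Newton step go back to Kozlov \cite{Ko} and Moser \cite{Mo}.

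\section{Normal form of the free energy}\label{sec:2}

The constants $c,C>0$ do not depend on $\la$ or $f$. Repeated indices are summed. We denote by $\av{\cdot}$ the average over a leaf, by $\|\cdot\|$ the corresponding $L^2$ norm, and by $\mathfrak t\subset\R^N$ the Lie algebra of $\TT$.

\subsection{Wave vectors and jets}

Choose linear coordinates $\theta=(\alpha,\beta)$ on $\TT$, with $\alpha\in H$, and set $D_i=Ke_i\cdot\del_\theta$, where $e_1,\dots,e_d$ is the standard basis. Then $D\,{\rm e}^{{\rm i}\nu\cdot\alpha}={\rm i}k_\nu{\rm e}^{{\rm i}\nu\cdot\alpha}$, and $\nu\mapsto k_\nu$ is an isomorphism onto the group generated by the $k_j$. Put $g=\sum_j\sin\theta_j$ in case (a). In the other cases all terms containing $g$ are to be omitted.

\begin{lemma}\label{lem:star}
(i) The $k_\nu$ are dense in $\R^d$, and the only unit vectors among them are the $\pm k_j$. There is $\tau$ such that $|k_\nu|$ and $||k_\nu|^2-1|$, when non-zero, are at least $c(1+|\nu|)^{-\tau}$.

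(ii) Every $G_0$-invariant bilinear form on $\R^d\times(\mathfrak t\oplus\mathfrak{so}(d))$ is a multiple of $(x;\xi,A)\mapsto Kx\cdot\xi$.

(iii) On a leaf, the $G_0$-invariant elements of $\ker(1+D^2)$ are spanned by $U^0$ and $g$. The $G_0$-invariant vectors of $\mathfrak t$ are the multiples of $(1,\dots,1)$ in case (a), and only $0$ otherwise.
\end{lemma}

\begin{proof}
The sum of the nearest neighbours of $k_j$ in $\{\pm k_i\}$ is an irrational multiple of $k_j$. Thus $Kx\in\Z^N$ forces $x=0$, which gives density. In the plane, a cyclotomic integer of modulus one is a root of unity, by Kronecker's theorem. In case (c) one has $k_i\cdot k_j=\pm1/\sqrt5$ for $i\ne j$, so that $|\sum n_jk_j|=1$ forces $\sum n_j^2=1$. The lower bounds are Liouville's inequality for the algebraic numbers $k_i\cdot k_j$.

If $x\mapsto(v_j\cdot x)_j$ is $G_0$-equivariant, then $v_j$ is fixed by the stabiliser of $k_j$ and hence is parallel to $k_j$. By transitivity the map is a multiple of $K$. Some element of $G_0$ acts trivially on $\mathfrak{so}(d)$ and fixes no non-zero vector: a rotation if $d=2$, and $-1$ if $d=3$. This proves (ii). Item (iii) follows from transitivity and, in cases (b) and (c), from $-1\in G_0$.
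\end{proof}

Let $\NN=(O(d)\times\TT)/G$, where $\mathsf g\in G$ acts by $(R,\theta)\mapsto(R\mathsf g^{-1},\mathsf g\theta)$. The patterns \eqref{eq:pattern} are parametrised by $\NN$. For $y\in J$ write $y'=(y_I)_{|I|<s}$. For $\xi\in\mathfrak t$ and $A\in\mathfrak a:=\mathfrak{so}(d)\oplus\R\,{\rm Id}$, let $\mathsf T_\theta(\xi,A)\in J$ be the jet at $0$ of
\begin{equation}\label{eq:jacobi}
v(x)=-\sum_j(\xi_j+k_j\cdot Ax)\sin(\theta_j+k_j\cdot x).
\end{equation}

\begin{lemma}\label{lem:jets}
For the unperturbed family, $(R,\theta)\mapsto(ju_{R,\theta}(0))'$ is an embedding of $\NN$. The map $(\xi,A)\mapsto\mathsf T_\theta(\xi,A)'$ is injective. The tangent space of $\MM$ at $ju_{1,\theta}(0)$ is $\mathsf T_\theta(\mathfrak t\oplus\mathfrak{so}(d))$, and it does not contain the vector $ju_{1,\theta}(0)$.
\end{lemma}

\begin{proof}
Consider either the difference of two unperturbed patterns, or a linear combination of $u_{1,\theta}$ and \eqref{eq:jacobi}. On any line through $0$ it solves a linear differential equation with constant coefficients of order $4N\le s$. So it vanishes identically if its jet of order $s-1$ does. All the assertions now follow from the linear independence of exponentials.
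\end{proof}

\subsection{Admissible families}

Write $L=|Py|^2/2\la+F$, with $F$ isotropic. For a family set $j_\ka U=(\ka^{|I|}D_IU)$ and $j=j_1$. On each leaf consider the functional $\AAA(U,\ka)=\av{L(j_\ka U)}$. We denote by $e(\beta)$ its value, by $E(\theta)$ its $L^2$ gradient with respect to $U$, and by $S(\beta)$ its derivative with respect to $\ka$. Thus $E=0$ is the Euler--Lagrange equation, $S$ is the stress, and
\begin{equation}\label{eq:eprime}
e'=\av{E\,\del_\beta U}+\ka'S .
\end{equation}

Fix an integer $M$, large in terms of $s,\tau,N$, to cover the finitely many derivatives lost in the constructions of this section.

\begin{defi}\label{def:adm}
A family is \emph{admissible} for $L$ if the functions $U-U^0$, $\ka-1$ and $h:=\la^{-1}Pj_\ka U$ have $C^M$ norm at most $\gamma$, the same is true of $F-L_0$ on the $1$-neighbourhood of $\MM$, and $\la\le\gamma$.
\end{defi}

The constant $\gamma$ will be small. Since $L_0$ and $\nabla L_0$ vanish on $\MM$, the functions
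\[
L(j_\ka U)=\tfrac12\la|h|^2+F(j_\ka U),\qquad\nabla L(j_\ka U)=P^Th+\nabla F(j_\ka U)
\]
are $O(\gamma)$ in $C^{M-s-2}$. In particular $\|e\|_{C^3}\le C\gamma$.

\subsection{Null Lagrangians}

Let the family be admissible. Translations act on $\NN$ through the commuting vector fields $X_i=\ka KR^{-1}e_i\cdot\del_\theta$. Set $U_I=X_IU$ and $\yy=(U_I):\NN\to J$, so that $\yy(R,\theta)=ju_{R,\theta}(0)$.

By Lemma \ref{lem:jets}, $\yy'$ is an embedding. For $y'$ in a fixed small neighbourhood of $\MM'$, let $m(y)\in\NN$ be the point for which $\yy'(m)$ is nearest to $y'$, and put $z=y-\yy(m)$. Along a field $u$, that is for $y=ju(x)$, define $\eta_i=\del_im-X_i(m)$. This is a function of $y$ alone, affine in the components of order $s$, and it vanishes where $z=0$. Therefore $|\eta|\le C|z|$ near $\MM$. Moreover
\begin{equation}\label{eq:dz}
\del_iz_I=z_{iI}-{\rm d}U_I(\eta_i),\qquad|I|<s .
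\end{equation}

Let $\LL_i$ be the Lie derivative along $X_i$, acting on functions and $1$-forms, and let $\Box=\LL_i\LL_i$. On the $\nu$-th Fourier mode in $\alpha$ one has $\LL_i={\rm i}\ka(Rk_\nu)_i+n_i$. The bounded matrices $n_i$ map ${\rm d}\alpha$ into the span of ${\rm d}\beta$ and ${\rm d}R$ and annihilate that span, so that $n_in_j=0$. By Lemma \ref{lem:star}(i), $\Box$ is invertible on each mode $\nu\ne0$, with inverse bounded by a power of $|\nu|$. We define $\Box^{-1}$ to be zero on the mode $\nu=0$.

Set $\Lambda=L\circ\yy$ and $(\Lambda^I)=\nabla L\circ\yy$. Define momenta by $p^I=0$ for $|I|>s$ and $p^I=\Lambda^I-X_ip^{iI}$ otherwise; then $p^\emptyset=E$. Finally let
\begin{gather*}
\phi^i=X_i\Box^{-1}\Lambda,\qquad q^i=p^{iI}{\rm d}U_I-{\rm d}\phi^i,\\
a^{ij}=\Box^{-1}(\LL_iq^j-\LL_jq^i),\qquad\rho^j=q^j-\LL_ia^{ij},\\
\Phi^i(y)=\phi^i+p^{iI}z_I+a^{ij}(\eta_j).
\end{gather*}
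In $\Phi^i$, and in similar expressions below, objects on $\NN$ are evaluated at $m(y)$.

\begin{lemma}\label{lem:nf}
Along any smooth field, wherever $m$ is defined, one has $L(ju)-\del_i\Phi^i(ju)=\widetilde L(ju)$, with
\begin{equation}\label{eq:nf}
\begin{aligned}
\widetilde L(y)={}&e+Ez_\emptyset+\rho^i(\eta_i)+\frac{|Pz|^2}{2\la}+\big(F(y)-F(\yy)-\nabla F(\yy)\cdot z\big)\\
&-{\rm d}p^{iI}(\eta_i)z_I-\tfrac12{\rm d}a^{ij}(\eta_i,\eta_j).
\end{aligned}
\end{equation}
Moreover
\begin{equation}\label{eq:rho}
\rho^i=\frac SN\,KR^{-1}e_i\cdot{\rm d}\theta-\LL_i\Box^{-1}(E\,{\rm d}U).
\end{equation}
\end{lemma}

\begin{proof}
Use $\del_im=X_i+\eta_i$. The definitions, \eqref{eq:dz} and Cartan's formula give
\begin{align*}
\del_i\phi^i&=\Lambda-e+{\rm d}\phi^i(\eta_i),\\
\del_i(p^{iI}z_I)&=\Lambda^Iz_I-Ez_\emptyset-p^{iI}{\rm d}U_I(\eta_i)+{\rm d}p^{iI}(\eta_i)z_I,\\
\del_i\big(a^{ij}(\eta_j)\big)&=(\LL_ia^{ij})(\eta_j)+\tfrac12{\rm d}a^{ij}(\eta_i,\eta_j).
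\end{align*}
In the last line we used $a^{ij}=-a^{ji}$ and $[X_i,X_j]=0$. Adding the three lines we find \eqref{eq:nf}.

Next, $\LL_i(p^{iI}{\rm d}U_I)=\Lambda^I{\rm d}U_I-E\,{\rm d}U={\rm d}\Lambda-E\,{\rm d}U$, so that $\LL_iq^i={\rm d}e-E\,{\rm d}U$. Since the $\LL_i$ commute and $\Box^{-1}{\rm d}e=0$,
\[
\rho^j=\av{q^j}+\LL_j\Box^{-1}\LL_iq^i=\av{q^j}-\LL_j\Box^{-1}(E\,{\rm d}U).
\]
The construction is $O(d)$-equivariant and $G_0$ preserves each leaf. Hence, at $R=1$, the average $\av q$ is a bilinear form as in Lemma \ref{lem:star}(ii). Its constant is found by integrating by parts:
\[
\av{q^i(X_i)}=\sum_{|I|\ge1}\av{p^IU_I}=\sum_I|I|\,\av{\Lambda^IU_I}=\ka S .
\]
As $\sum_i|Ke_i|^2=N$, this gives \eqref{eq:rho}.
\end{proof}

The forms and functions $\phi,p,q,a,\rho$ are $O(\gamma)$, together with the derivatives we shall use. The next lemma reduces Theorem \ref{thm:1} to an inequality.

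\begin{lemma}\label{lem:cal}
Let $F=L_0+f$ satisfy Hypotheses \ref{hyp:1} and \ref{hyp:2}, with $\e\le\gamma$ and $\gamma$ small. Suppose that an admissible family satisfies, on every leaf,
\begin{equation}\label{eq:goal}
\|E(\cdot,\beta)\|_{C^M}+|S(\beta)|\le\gamma^{1/3}\big(e(\beta)-e_*\big)^{1/2},\qquad e_*:=\min e .
\end{equation}
Then items 1 and 2 of Theorem \ref{thm:1} hold with $\Omega_*=\{e=e_*\}$.
\end{lemma}

\begin{proof}
The vector $z'$ is normal to $\yy'(\NN)$, so $z$ is uniformly transversal to $\yy(\NN)$. By Hypothesis \ref{hyp:1}, the Taylor remainder of $F$ in \eqref{eq:nf} is at least $c|z|^2$ in a fixed neighbourhood $\mathcal V$ of $\MM$. The last two terms of \eqref{eq:nf} are $O(\gamma|z|^2)$. By \eqref{eq:rho} and \eqref{eq:goal}, the terms containing $E$ and $\rho$ are at most $C\gamma^{1/3}(e-e_*)^{1/2}|z|$ in modulus. Hence
\[
\widetilde L-e_*\ge\tfrac12(e-e_*)+c|z|^2\qquad\text{on }\mathcal V .
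\]

Take a fixed cut-off $\chi(y')$, equal to $1$ on $\mathcal V$ and supported where $m$ is defined. Then $|\chi\Phi|\le C(1+|y|)$, and $\del_i(\chi\Phi^i)$ is a continuous function of $y$ bounded by $C\gamma(1+|y|^2)$. Outside $\mathcal V$ one has $L\ge c(1+|y|^2)$. Therefore
\begin{equation}\label{eq:cal}
L(ju)=e_*+\del_i\big((\chi\Phi^i)(ju)\big)+Z(ju),
\end{equation}
where $Z\ge0$ on $J$, and $Z=0$ exactly at the points $\yy(R,\theta)$ with $\beta\in\Omega_*$. By the growth bounds and density, the identity for $\del_i(\chi\Phi^i)$, and hence \eqref{eq:cal}, holds in the sense of distributions for all $u\in H^s_{\rm loc}$.

Item 1 follows from \eqref{eq:goal} and \eqref{eq:cal}. A translation invariant field of finite energy has $\mathbb E\int_{[0,1]^d}|ju|^2<\infty$, so the divergence has zero mean. Its energy density is then at least $e_*$, with equality if and only if $Z(ju)=0$ almost everywhere, almost surely. In that case $z=0$ and $\del_im=X_i(m)$. Thus $m(x)$ is an orbit of the translations, and $u=u_{R,\theta}$ with $\beta\in\Omega_*$.
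\end{proof}

\subsection{A Korn inequality}

Fix a leaf. Let $\Pi$ be the projection on the modes with $|k_\nu|\le k_0$, where $2k_0$ is smaller than all distances between the points $\pm k_j$. We call $\xi$ \emph{slow} if $\Pi\xi=\xi$. Let $BW$ be the orthogonal projection on $\mathfrak t$ of the vector $(-2\Pi(W\sin\theta_j))_j$. For slow $\mathfrak t$-valued $\xi$ one has $B(\xi\cdot\del U^0)=\xi$, where $\del=\del_\theta$.

\begin{lemma}\label{lem:korn}
Let $\xi$ be slow and $\mathfrak t$-valued, let $j\zeta$ and $\vartheta$ be in $L^2$, and set $W=\xi\cdot\del U^0+\zeta$. Let $n(\theta)$ be the distance of $jW+\vartheta\,\mathsf T_\theta(0,{\rm Id})$ from $\mathsf T_\theta(\mathfrak t\oplus\mathfrak{so}(d))$. Then
\[
\|D\xi\|+\|\vartheta\|+\|j\zeta\|\le C\big(\|n\|+\|B\zeta\|\big).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:jets}, $\mathsf T_\theta$ has a smooth left inverse which depends on $y$ only through $y'$. Apply it to $jW(\theta)$, and call the result $(\hat\xi,\hat A)\in\mathfrak t\oplus\mathfrak a$. Then, pointwise,
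\[
jW=\mathsf T_\theta(\hat\xi,\hat A)+O(n),\qquad|\vartheta|\le C(|\hat A|+n).
\]
The matrix $D\hat\xi-K\hat A$ is a linear function of $jW(\theta)$. It vanishes when $jW(\theta)$ is in the range of $\mathsf T_\theta$, because translating \eqref{eq:jacobi} by $x$ replaces $(\theta,\xi,A)$ with $(\theta+Kx,\xi+KAx,A)$. Hence $|D\hat\xi-K\hat A|\le Cn$.

For $0\ne A\in\mathfrak a$ the matrix $KA$ has rank at least two. By compactness, $|\Xi-KA|\ge c(|\Xi|+|A|)$ for all real matrices $\Xi$ of rank at most one. Apply this to the real and imaginary parts of each Fourier coefficient of $D\hat\xi-K\hat A$. We obtain $\|D\hat\xi\|+\|\hat A\|+\|\vartheta\|\le C\|n\|$, and so $\|\hat\xi-\Pi\hat\xi\|\le C\|n\|$.

Since $W=\hat\xi\cdot\del U^0+O(n)$, we have $\|\xi+B\zeta-\Pi\hat\xi\|\le C\|n\|$. This bounds $\|\xi-\hat\xi\|$ and $\|D\xi\|$. All higher derivatives of the slow function $\xi$ are bounded in norm by $C\|D\xi\|$. Thus $\|j\zeta-\mathsf T_\theta(\hat\xi-\xi,\hat A)\|\le C(\|n\|+\|D\xi\|)$, which bounds $\|j\zeta\|$.
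\end{proof}

\section{Convergence of the iterative scheme}

It remains to construct a family satisfying \eqref{eq:goal}. We introduce a counterterm $\mu(\beta)$, with $\mu g$ invariant under $G$, and call
\[
(r,S),\qquad r:=E-\mu g,
\]
the \emph{residual}. Its vanishing is the range equation. We first show how to reduce the residual on the leaves where $e$ has a certain property. Then we show that those leaves are the only ones that matter.

\subsection{Formal analysis}

The starting point is a truncated power series, of the kind used in \cite{IR1}.

\begin{lemma}\label{lem:series}
Given $A_1$ and $M_1\ge M+s$, there is $\ell$ such that the following holds for $F=L_0+f$ and $\e,\la$ small. There are a family and a counterterm, uniformly bounded in $C^{M_1}(\TT)$, whose residual is $O(\la^{A_1})$ in $C^{M_1}(\TT)$. Moreover $U-U^0$, $\ka-1$ and $h$ are $O(\e+\la)$ in $C^M$.
\end{lemma}

\begin{proof}
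Put $U=a(\beta)U^0+\la V$ and $\ka^2=1+\la b(\beta)$, with $V$ orthogonal to $\ker(1+D^2)$ on each leaf. One has
\[
\av{|Pj_\ka U|^2}=\sum_\nu w(\ka^2|k_\nu|^2)\,(1-\ka^2|k_\nu|^2)^2|U_\nu|^2,\qquad w(x)=\sum_{i=0}^{s-2}x^i .
\]
Let $\AAA_F$ and $E_F$ be the contributions of $F$ to $\AAA$ and $E$. By Lemma \ref{lem:star}(iii), the part of $E$ in the kernel is a combination of $U^0$ and $g$. Define $\mu$ as the coefficient of $g$. The remaining equations are regular in $\la$, and at $\la=0$ they read
\begin{gather*}
\del_a\AAA_F(aU^0,1)=0,\qquad(s-1)Na^2b+\del_\ka\AAA_F(aU^0,1)=0,\\
w(-D^2)(1+D^2)^2V+E_F(aU^0,1)^\perp=0 .
\end{gather*}
For $f=0$ they are solved by $a=1$, $b=0$, $V=0$, and there $\del_a^2\AAA_F\ge c$ by Lemma \ref{lem:jets} and Hypothesis \ref{hyp:1}. For small $\e$ we solve them in the order written, using the implicit function theorem and Lemma \ref{lem:star}(i). This gives $a-1,b,V=O(\e)$.

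At each further order in $\la$ one has to invert the linearisation of the same triangular system, with a finite loss of derivatives. The coefficients are unique, hence $G$-invariant. We stop at order $A_1$ and take $\ell$ large. The bound on $h$ follows from $\la^{-1}(1+\ka^2D^2)U=-abU^0+(1+\ka^2D^2)V$.
\end{proof}

For the Newton step we use the scales
\begin{equation}\label{eq:scales}
0<\sigma\le\la^2,\qquad t=\sigma^{A_0},\qquad\delta=t^4 .
\end{equation}
The constants are chosen in this order: $M$ large, $\gamma$ small, $A_0$ large, a further exponent $A$ large, $\ell$ large, and finally $\e_0,\la_0$ small.

\begin{defi}\label{def:prop}
A leaf $\beta_0$ has \emph{property 1-$\delta$} if $|e'(\beta_0)|\le\delta^{1/3}$ and $e''(\beta_0)\ge-\delta^{1/3}$.
\end{defi}

For a set $\Omega$ of leaves and $0<x\le1$, let $\DD_x$ be the complex domain $|{\rm Im}\,\alpha|<x\sigma$, $\dist(\beta,\Omega)<x\delta$.

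\begin{defi}\label{def:approx}
A \emph{$\sigma$-approximation on $\Omega$} consists of an isotropic $F$, an admissible family and a counterterm such that:
\begin{enumerate}
\item $\Omega$ is $G$-invariant and its points have property 1-$\delta$;
\item $F$ is entire, and its derivatives up to order $M$ are bounded by a fixed constant for $\dist({\rm Re}\,y,\MM)\le1$ and $|{\rm Im}\,y|\le C_0\sigma$;
\item $U,\ka,\mu$ extend holomorphically to $\DD_1$, and the bounds on $U-U^0$, $\ka-1$, $h$ in Definition \ref{def:adm} hold there;
\item the supremum $\varrho$ of $|r|+|S|$ on $\DD_1$ is at most $\sigma^A$.
\end{enumerate}
Here $C_0$ is fixed so that item 3 implies $|{\rm Im}\,j_\ka U|\le C_0\sigma/2$.
\end{defi}

Fix $(\alpha_0,\beta)\in\DD_{1/2}$. We work on the real torus $H$, and evaluate all coefficients, including those of $B$, at $(\alpha+\alpha_0,\beta)$. Consider the complex Hilbert space of triples $X=(\xi,\zeta,\dot\ka)$, where $\xi\in L^2$ is slow with values in $\mathfrak t\otimes\mathbb C$, $j\zeta\in L^2$, and $\dot\ka\in\mathbb C$. Set
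\[
W=\xi\cdot\del U+\zeta,\qquad\vartheta=\dot\ka-\xi\cdot\del\ka,\qquad[X]^2=\|D\xi\|^2+\|\vartheta\|^2+\|j\zeta\|^2 .
\]
Define the bounded bilinear form
\[
\BB(X,\tilde X)={\rm d}^2\AAA\big((W,\dot\ka),(\tilde W,\tilde{\dot\ka})\big)+\av{B\zeta\cdot B\tilde\zeta}+t\av{\xi\cdot\tilde\xi}.
\]

\begin{lemma}\label{lem:coercive}
For a $\sigma$-approximation one has ${\rm Re}\,\BB(X,\overline X)\ge c\,([X]^2+t\|\xi\|^2)$.
\end{lemma}

\begin{proof}
Suppose first that $(\alpha_0,\beta)$ is real. A divergence has zero mean along a quasi-periodic field. So we may replace $L$ with $\widetilde L$ in $\AAA$, keeping $\widetilde L$ fixed while $(U,\ka)$ is varied. Let $\Gamma(\theta)$ and $\mathsf H(\theta)$ be the gradient and the Hessian of $\widetilde L$ at $\yy(1,\theta)$. Then
\begin{equation}\label{eq:second}
{\rm d}^2\AAA=\av{\mathsf H(\dot y,\tilde{\dot y})+\Gamma\cdot\ddot y},
\end{equation}
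where $\dot y=j_\ka W+\dot\ka\,\del_\ka j_\ka U$ and $\ddot y$ is the mixed second variation of $j_\ka U$.

The functions $\Gamma$ and $\mathsf H$ are obtained from $U$, $\ka$, $h$ and the derivatives of $F$ along $\yy$ by differentiation, by $\Box^{-1}$, and by rational operations whose denominators stay away from zero. Thus they extend to $\DD_{1/2}$. By analytic continuation, \eqref{eq:second} and the identities below hold there too.

Let $T_a=\del_{\theta_a}\yy(1,\theta)$, where the derivative acts also on $\ka(\beta)$. Then $\dot y=\xi^aT_a+Y$, with
\[
Y=j_\ka\zeta+\big(j_\ka(\xi^a\del_aU)-\xi^aj_\ka\del_aU\big)+\vartheta\,\del_\ka j_\ka U .
\]
The bracket contains only derivatives of $\xi$, so $\|Y\|\le C[X]$. Differentiating the identities $\nabla\widetilde L\circ\yy=\Gamma$ and $\widetilde L\circ\yy=e$ we get
\begin{equation}\label{eq:ward}
\mathsf HT_a=\del_a\Gamma,\qquad\mathsf H(T_a,T_b)=\del_a\del_be-\Gamma\cdot\del_aT_b .
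\end{equation}

By \eqref{eq:nf} and \eqref{eq:rho}, $\Gamma$ is linear in $(e',E,S)$. Write $E=\mu g+r$ and eliminate $\mu$ by means of \eqref{eq:eprime}; this is possible since $\av{g\,\del_\beta U}=-1/2+O(\gamma)$. We obtain $\Gamma=e'\Gamma_1+\Gamma_2$, where $\Gamma_1$ is bounded in $C^1$ and $\Gamma_2$ is linear in the residual. For $A$ large, Cauchy's estimates give $\|\Gamma_2\|_{C^1}\le\delta$ on $\DD_{1/2}$.

By property 1-$\delta$ at a point $\beta_0\in\Omega$ with $|\beta-\beta_0|<\delta$, one has
\[
e'(\beta)=O(\delta^{1/3}),\qquad e''(\beta)=e_++O(\delta^{1/3}),\qquad0\le e_+\le C\gamma,
\]
where $e_+=\max\{e''(\beta_0),0\}$. Take $\tilde X=\overline X$, and call $\xi^\beta$ the $\beta$-component of $\xi$. From \eqref{eq:second} and \eqref{eq:ward} we find
\begin{equation}\label{eq:split}
{\rm d}^2\AAA=\av{\mathsf H(Y,\tilde Y)}+e_+\|\xi^\beta\|^2+O\big(e_+\|\xi^\beta\|\,[X]\big)+O\big(\delta^{1/3}([X]+\|\xi\|)^2\big).
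\end{equation}
The second and third terms together have real part at least $-C\gamma[X]^2$. This is where the sign of $e''$ is used. The last term is negligible compared with $[X]^2+t\|\xi\|^2$, since $\delta^{1/3}=t^{4/3}$.

It remains to treat the first term. At real points, \eqref{eq:nf} shows that $\mathsf H$ is the sum of a non-negative matrix, coming from $|Pz|^2/2\la$, and of $\Hess L_0(jU^0)+O(\gamma)$. Also, $Y$ differs by $O(\gamma[X])$ in norm from the same expression formed with $U^0$ and $\ka=1$. Hypothesis \ref{hyp:1} and Lemma \ref{lem:korn}, applied to real and imaginary parts, give
\[
\av{\mathsf H(Y,\overline Y)}+\|B\zeta\|^2\ge c[X]^2 .
\]
At complex points the coefficients of this form change by $O(\sigma/\la)=O(\la)$, and $\tilde\vartheta$ differs from $\overline\vartheta$ by $O(\delta|\xi|)$. Both errors are absorbed, by \eqref{eq:scales}.
\end{proof}

\begin{lemma}\label{lem:step}
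For a $\sigma$-approximation there are corrections $W,\dot\ka,\dot\mu$, holomorphic on $\DD_{1/3}$ and bounded there by $\varrho/t$, which are real and respect the symmetry $G$ at real points. The residual of $(U+W,\ka+\dot\ka,\mu+\dot\mu)$ is at most $\sigma\varrho$ on $\DD_{1/4}$.
\end{lemma}

\begin{proof}
Below, $C_1$ denotes exponents which do not depend on $A_0$ or $A$. The vector $\av{r\,\del U}+S\,\del\ka$ is $G_0$-invariant. By Lemma \ref{lem:star}(iii) we can choose $\dot\mu=O(\varrho)$ so that, with $r_1=r-\dot\mu g$, the function $r_1\del U+S\,\del\ka$ has zero mean. By Lemma \ref{lem:star}(i) and analyticity, the functional
\[
\mathcal R(\tilde X):=\av{r_1\tilde W}+S\tilde{\dot\ka}=\av{r_1\tilde\zeta}+S\av{\tilde\vartheta}+\av{(r_1\del U+S\,\del\ka)\cdot\tilde\xi}
\]
is then bounded by $\sigma^{-C_1}\varrho\,[\tilde X]$. By Lemma \ref{lem:coercive} and the Lax--Milgram theorem, the equation $\BB(X,\cdot)=-\mathcal R$ has a unique solution, and
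\[
[X]+\sqrt t\,\|\xi\|\le\sigma^{-C_1}\varrho .
\]

Test the equation with $\tilde X=(\tilde\xi,-\tilde\xi\cdot\del U,0)$, for which $\tilde W=0$. This gives $\av{B\zeta\cdot B(\tilde\xi\cdot\del U)}=t\av{\xi\cdot\tilde\xi}$. The choice $\tilde\xi=\overline{B\zeta}$ yields $\|B\zeta\|\le2t\|\xi\|$. Testing with $\tilde\xi=0$ shows that the new residual, linearised in the corrections, equals $(-B^TB\zeta,0)$. Its norm is at most $\sigma^{-C_1}\sqrt t\,\varrho$.

The solution depends holomorphically on $(\alpha_0,\beta)$. By uniqueness, a real change of $\alpha_0$ translates it. Hence the solutions for the various $\alpha_0$ are the restrictions of one holomorphic function. The $L^2$ bounds then give uniform bounds, also for derivatives, on smaller domains at the cost of a factor $\sigma^{-C_1}$. Uniqueness also gives reality and symmetry.

Adding the Taylor remainder, and recalling that $1/\la\le1/\sigma$, we bound the new residual by $\sigma^{-C_1}(\sqrt t+\varrho/t)\varrho$. The assertions follow by taking $A_0$, and then $A$, large.
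\end{proof}

\subsection{Rigorous analysis: phase locking}

Property 1-$\delta$ may fail on many leaves. However, it holds near the minimum of $e$, whatever $f$ is.

\begin{lemma}\label{lem:lock}
For an admissible family one has $|e'|^2\le C\gamma(e-\min e)$. Every $\beta_0$ with $e(\beta_0)\le\min e+\delta$ has property 1-$\delta$.
\end{lemma}

\begin{proof}
Recall that $\|e\|_{C^3}\le C\gamma$. The first assertion follows by optimising in $x$ the inequality $\min e\le e(\beta)+xe'(\beta)+C\gamma x^2$. For the bound on $e''$, take $x=2\delta^{1/3}$ in
\[
-2\delta\le e(\beta_0+x)+e(\beta_0-x)-2e(\beta_0)\le x^2e''(\beta_0)+C\gamma x^3 .\qedhere
\]
\end{proof}

We shall use analytic smoothing, in the following form \cite[Lemma 3]{Sa}. Let $\varphi$ have bounded derivatives up to order $\ell$ on a Euclidean space. Let $\varphi_\sigma$ be its convolution, at scale $\sigma$, with a fixed radial kernel whose Fourier transform is smooth, compactly supported and equal to $1$ near $0$. Then $\varphi_\sigma$ is entire and, for $|a|\le\ell$ and $|v|\le C_0\sigma$,
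\begin{equation}\label{eq:smooth}
\Big|\del^a\varphi_\sigma(x+{\rm i}v)-\sum_{|b|\le\ell-|a|}\del^{a+b}\varphi(x)\frac{({\rm i}v)^b}{b!}\Big|\le C_\ell\|\varphi\|_{C^\ell}\,\sigma^{\ell-|a|}.
\end{equation}
This operation preserves invariance under isometries.

\begin{lemma}\label{lem:aux}
Under Hypotheses \ref{hyp:1} and \ref{hyp:2}, with $\ell$ large and $\e,\la$ small, there is an admissible family satisfying \eqref{eq:goal}, with $U-U^0$ and $\ka-1$ of order $\e+\la$ in $C^M$.
\end{lemma}

\begin{proof}
Set $\sigma_n=8^{-n}\la^2$, and define $t_n,\delta_n$ by \eqref{eq:scales}. Multiply $L_0+f$ by a radial cut-off supported in $\mathcal U$ and equal to $1$ on the $1$-neighbourhood of $\MM$. Let $F_n$ be the smoothing of the product at scale $\sigma_n$.

We construct $(U_n,\ka_n,\mu_n)$, defined on all of $\TT$, which together with $F_n$ form a $\sigma_n$-approximation on
\[
\Omega_n=\{\beta:\ e_n(\beta)\le\min e_n+\delta_n\}.
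\]
Here $e_n$ is the averaged energy of the $n$-th family, computed with $F_n$. Item 1 of Definition \ref{def:approx} follows from admissibility by Lemma \ref{lem:lock}, and item 2 follows from \eqref{eq:smooth}. So only admissibility and items 3 and 4 need to be checked.

For $n=0$, take the functions of Lemma \ref{lem:series}, with $A_1,M_1$ large in terms of $A$, and smooth them at scale $\sigma_0$. By \eqref{eq:smooth}, the bounds of Definition \ref{def:adm} hold with $C(\e+\la)\le\gamma/2$ on the complex strip of width $\sigma_0$ around $\TT$. The residual is $O(\sigma_0^{A+1})$ in $C^{A}(\TT)$, and its derivatives of order $A+1$ are $O(1/\la)$ on the strip. By Taylor's formula it is at most $\sigma_0^A$ on the whole strip.

Suppose that the $n$-th approximation has been constructed, with residual $\varrho_n$. Take a $G$-invariant cut-off $\chi_n(\beta)$, equal to $1$ within distance $\delta_n/8$ of $\Omega_n$ and to $0$ beyond distance $\delta_n/4$, with $i$-th derivative $O(\delta_n^{-i})$. With the corrections of Lemma \ref{lem:step}, define
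\[
(U_{n+1},\ka_{n+1},\mu_{n+1})=(U_n,\ka_n,\mu_n)+\chi_n\,(W,\dot\ka,\dot\mu).
\]
If $A$ is large, Cauchy's estimates bound the increment by $\la\delta_n^3$ in $C^{M+2s}(\TT)$. The same bound holds for the corrections on $\DD_{1/4}$. These bounds are summable, so admissibility is preserved.

For $\ell$ large we also get $|e_{n+1}-e_n|\le\delta_n^2$. Since $\delta_{n+1}+2\delta_n^2\le\delta_n$, it follows that $\Omega_{n+1}\subset\Omega_n$. Hence the new complex domain lies in the old $\DD_{1/8}$, and $\chi_n=1$ at its real points. This gives item 3. Finally, Lemma \ref{lem:step} and \eqref{eq:smooth} give
\begin{equation}\label{eq:rec}
\varrho_{n+1}\le\sigma_n\varrho_n+C_\ell\,\sigma_n^{\ell-M},
\end{equation}
which is at most $\sigma_{n+1}^A$ if $\ell>A+M$ and $\la$ is small. The induction is complete.

Since $f$ is $C^\infty$, \eqref{eq:rec} holds for every $\ell$, with a constant depending on $f$. Thus $\varrho_n$ decays faster than any power of $\sigma_n$, and the sequence converges in $C^\infty(\TT)$. The limit $(U,\ka,\mu)$ is the \emph{auxiliary family}. It is admissible for $F=L_0+f$, it is as close to the unperturbed family as claimed, and $|e-e_n|\le2\delta_n^2$.

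We claim that its residual satisfies
\begin{equation}\label{eq:final}
\|r(\cdot,\beta)\|_{C^M}+|S(\beta)|\le e(\beta)-e_* .
\end{equation}
On $\Omega_n$ the left hand side is at most $\delta_n^2$. This follows from the bounds on $\varrho_n$, on the later increments and on $F-F_n$. For $n=0$ the same bound holds on every leaf. On the other hand, $e-e_*\ge\delta_n-4\delta_n^2$ outside $\Omega_n$. Since $\delta_{n+1}/\delta_n$ is constant and $\delta_0$ is small, \eqref{eq:final} follows outside $\Omega_0$ and on each $\Omega_n\setminus\Omega_{n+1}$. On $\bigcap_n\Omega_n$, where all the cut-offs equal $1$, the residual vanishes. This proves \eqref{eq:final}.

By \eqref{eq:eprime} and \eqref{eq:final} one has $|\mu|\le C|e'|+C(e-e_*)$. Lemma \ref{lem:lock} and the bound $e-e_*\le C\gamma$ now give
\[
\|E(\cdot,\beta)\|_{C^M}+|S(\beta)|\le C\gamma^{1/2}\big(e(\beta)-e_*\big)^{1/2},
\]
which implies \eqref{eq:goal}.
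\end{proof}

Theorem \ref{thm:1} follows from Lemmas \ref{lem:aux} and \ref{lem:cal}.

\subsection{The quartic free energy}

We now prove Theorem \ref{thm:2}. For $0\le m\le s$ define linear forms on $J$ by $c_{\pm m}(ju)=(-{\rm i})^m(\del_1\pm{\rm i}\del_2)^mu$. Consider the polynomial
\begin{equation}\label{eq:quartic}
|Py|^2+|Py|^4+\sum_{m,n=-s}^{s-2N}\big|c_{m+2N}\bar c_{n+2N}-c_m\bar c_n\big|^2+\sum_{l=0}^{2N-1}\Big|\sum_{m=0}^{2N-1}c_{m+l}\bar c_m-N^2\delta_{l,0}\Big|^2,
\end{equation}
where $\delta_{l,0}$ is the Kronecker symbol. It is invariant under rotations. Let $L_0$ be its average with its mirror image, so that $L_0=N^4+Q_2+Q_4$ with $Q_2,Q_4$ isotropic and homogeneous.

We check Hypothesis \ref{hyp:1}. The polynomial \eqref{eq:quartic} vanishes on $\MM$. Conversely, suppose that it vanishes at $y$. Since $Py=0$, the jet is determined by the $c_m$. The term $l=0$ shows that these are not all zero. The first sum then gives $c_{m+2N}=\omega c_m$ for some $|\omega|=1$. Hence $c_m=\sum_ka_kk^m$, where $k$ runs over the roots of $k^{2N}=\omega$, and $y$ is the jet of the real function $\sum_ka_k{\rm e}^{{\rm i}k\cdot x}$. The second sum gives $2N\sum_k|a_k|^2k^l=N^2\delta_{l,0}$, that is $|a_k|=1/2$. So $y\in\MM$.

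The same argument applies to the equations linearised at a point of $\MM$. They give $P\dot y=0$, then $\dot c_{m+2N}=\omega\dot c_m+\dot\omega c_m$ with $\dot\omega/\omega$ imaginary, and then the vanishing of the variations of the $|a_k|^2$. Thus the kernel of $\Hess L_0$ is the tangent space of $\MM$.

Finally, $Q_4(y)=0$ implies $Py=0$, $c_0=\dots=c_{2N-1}=0$ and $|c_{m+2N}|=|c_m|$, so that $y=0$. Hence $Q_4\ge c|y|^4$, and Hypothesis \ref{hyp:1} holds.

Now replace $u$ with $\sqrt\la\,u$ in the Lagrangian of Theorem \ref{thm:2}, divide by $\la^2$ and add $N^4$. The result is \eqref{eq:L} with $f(y)=\la^{-2}\Psi(\sqrt\la\,y)$. As $\la\to0$, this function converges in $C^\ell(\mathcal U)$ to the quartic Taylor polynomial of $\Psi$, whose norm is at most $C\e_1$. Moreover $f\ge-\e_1|y|^4\ge-C\e_1(1+L_0)$. If $\e_1$ is small, Hypothesis \ref{hyp:2} holds with $\e\le\e_0$ for all small $\la$, and Theorem \ref{thm:1} applies. \qed

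\begin{thebibliography}{99}
\small
\bibitem{Bak} P. Bak, \emph{Phenomenological theory of icosahedral incommensurate (``quasiperiodic'') order in Mn-Al alloys}, Phys. Rev. Lett. 54 (1985).
\bibitem{BL} X. Blanc, M. Lewin, \emph{The crystallization conjecture: a review}, EMS Surv. Math. Sci. 2 (2015).
\bibitem{BI} B. Braaksma, G. Iooss, \emph{Existence of bifurcating quasipatterns in steady B\'enard--Rayleigh convection}, Arch. Ration. Mech. Anal. 231 (2019).
\bibitem{BIS} B. Braaksma, G. Iooss, L. Stolovitch, \emph{Proof of quasipatterns for the Swift--Hohenberg equation}, Comm. Math. Phys. 353 (2017).
\bibitem{Con} G. Contreras, \emph{Ground states are generically a periodic orbit}, Invent. Math. 205 (2016).
\bibitem{CG1} L. Corsi, G. Gentile, \emph{Oscillator synchronisation under arbitrary quasi-periodic forcing}, Comm. Math. Phys. 316 (2012).
\bibitem{CG} L. Corsi, G. Gentile, \emph{Resonant tori of arbitrary codimension for quasi-periodically forced systems}, arXiv preprint (2014).
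\bibitem{GH} M. Giaquinta, S. Hildebrandt, \emph{Calculus of Variations I, II}, Springer, 1996.
\bibitem{IR1} G. Iooss, A.M. Rucklidge, \emph{On the existence of quasipattern solutions of the Swift--Hohenberg equation}, J. Nonlinear Sci. 20 (2010).
\bibitem{IR2} G. Iooss, A.M. Rucklidge, \emph{Patterns and quasipatterns from the superposition of two hexagonal lattices}, SIAM J. Appl. Dyn. Syst. 21 (2022).
\bibitem{Ko} S.M. Kozlov, \emph{Reducibility of quasiperiodic differential operators and averaging}, Trudy Moskov. Mat. Obshch. 46 (1983).
\bibitem{Lev} D. Levine, T.C. Lubensky, S. Ostlund, S. Ramaswamy, P.J. Steinhardt, J. Toner, \emph{Elasticity and dislocations in pentagonal and icosahedral quasicrystals}, Phys. Rev. Lett. 54 (1985).
\bibitem{LP} R. Lifshitz, D.M. Petrich, \emph{Theoretical model for Faraday waves with multiple-frequency forcing}, Phys. Rev. Lett. 79 (1997).
\bibitem{MRRZ} I. Melbourne, J. Rademacher, B. Rink, S. Zelik, \emph{Quasicrystals in pattern formation, Parts I and II}, arXiv preprints.
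\bibitem{MT} N.D. Mermin, S.M. Troian, \emph{Mean-field theory of quasicrystalline order}, Phys. Rev. Lett. 54 (1985).
\bibitem{Mi} J. Mi\c{e}kisz, \emph{Stable quasicrystalline ground states}, J. Stat. Phys. 88 (1997).
\bibitem{Mo} J. Moser, \emph{A stability theorem for minimal foliations on a torus}, Ergodic Theory Dynam. Systems 8* (1988).
\bibitem{Rad} C. Radin, \emph{Crystals and quasicrystals: a continuum model}, Comm. Math. Phys. 105 (1986).
\bibitem{RR} A.M. Rucklidge, W.J. Rucklidge, \emph{Convergence properties of the 8, 10 and 12 mode representations of quasipatterns}, Phys. D 178 (2003).
\bibitem{Sa} D.A. Salamon, \emph{The Kolmogorov--Arnold--Moser theorem}, Math. Phys. Electron. J. 10 (2004).
\end{thebibliography}

\end{document}
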